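\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\FIN}{\mathcal{F}in}
\newcommand{\CYC}{\mathcal{C}yc}
\newcommand{\VCYC}{\mathcal{VC}yc}
\newcommand{\AM}{\mathcal{A}m}
\newcommand{\uE}{\underline{E}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\dd}{d}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{quesA}{Question A}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{corI}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
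\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Brown's Question on Proper Actions]{Linear Groups, Smith Theory, and Brown's Question on Proper Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Brown asked in 1977 whether a group of finite virtual cohomological dimension $n$ always acts properly on a contractible complex of dimension $n$. Counterexamples were known for $n=2$, and under the additional requirement that the complex be a classifying space for the family of finite subgroups. By combining Smith theory with norm relations in a finite group, we show that the answer is negative for every $n\geq 2$, even for hyperbolic groups that are linear over $\BZ$. We also construct CAT(0) groups for which the least possible dimension is any prescribed integer between $n$ and $3n/2$, and cannot be lowered by allowing virtually cyclic, or even amenable, stabilizers.
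\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a group and let $\mathcal F$ be a family of subgroups of $G$. The classifying space $E_{\mathcal F}G$ is a $G$-CW-complex with stabilizers in $\mathcal F$ in which each member of $\mathcal F$ has a contractible fixed point set. We write $\gd_{\mathcal F}(G)$ for the least dimension of such a complex. Dropping the condition on fixed point sets leads to a smaller number:
\[
\dd_{\mathcal F}(G)=\min\{\dim X \mid X \text{ a contractible $G$-CW-complex with stabilizers in } \mathcal F\}.
\]
The families that concern us are $\FIN$, $\CYC$, $\VCYC$ and $\AM$, consisting of the finite, cyclic, virtually cyclic and amenable subgroups. As usual $\uE G$ stands for $E_{\FIN}G$, and a $G$-CW-complex is called proper if its stabilizers are finite.

In their study of classifying spaces of linear groups, von Puttkamer and Wu \cite[Section 3]{vPW} observe that $\vcd(G)\leq \gd_{\CYC}(G)+1$ for a finitely generated linear group $G$ in characteristic zero. Bounds of this type do not depend on the fixed point sets. Every virtually torsion-free group satisfies
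\[
\vcd(G)\leq \dd_{\FIN}(G)\qquad\text{and}\qquad \vcd(G)\leq \dd_{\VCYC}(G)+1,
\]
see \cite[VIII.2]{Br82}. The basic problem is the opposite one, namely to turn the algebraic dimension into an action. Serre showed that $\dd_{\FIN}(G)$ is finite whenever $\vcd(G)$ is \cite[VIII.11]{Br82}, but his construction multiplies the dimension by the index of a torsion-free subgroup. At the Durham symposium of 1977, Brown asked whether this loss can be avoided.

\begin{quesA}[Brown \cite{Br79}, {\cite[VIII.11]{Br82}}]
Let $G$ be a virtually torsion-free group with $\vcd(G)=n<\infty$. Does there exist a contractible proper $G$-CW-complex of dimension $n$?
\end{quesA}

For torsion-free groups and $n\neq 2$ the answer is positive by the theorems of Eilenberg--Ganea and Stallings--Swan. It is also positive for virtually free groups, for $\Out(F_k)$ \cite{CV}, and, for $n\geq 3$, for Coxeter groups \cite{Be} and mapping class groups \cite{AMP}.

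The \emph{strong form} of Question A asks whether $\gd_{\FIN}(G)=\vcd(G)$. It was answered negatively by Leary and Nucinkis \cite{LN}. Leary and Petrosyan \cite{LP} found counterexamples with a cocompact model for $\uE G$, among them groups with $\vcd(G)=2k$ and $\gd_{\FIN}(G)=3k$, and further ones are due to Petrosyan and Prytu{\l}a \cite{PP}. A lower bound for $\gd_{\FIN}$ gives no lower bound for $\dd_{\FIN}$, because a finite group acting on a contractible complex may have a complicated fixed point set, or none at all. Question A itself, often called the \emph{weak form} of Brown's conjecture, was answered negatively for $n=2$ in \cite{LP}. This is the dimension in which even the torsion-free case is exceptional. To our knowledge the question has remained open for every $n\geq 3$; see the discussion in \cite{PP}. Our first theorem settles it.

\begin{thmI}[\ref{thm-hyperbolic}]
Let $n\geq 2$ and let $p$ be a prime. There exists a hyperbolic group $G$, linear over $\BZ$, such that $\vcd(G)=n$ and every $\BF_p$-acyclic proper $G$-CW-complex has dimension at least $n+1$.

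For $p=2$ the group contains a right-angled Coxeter group as a subgroup of index $12$. For odd $p$ the dimension bound also holds for complexes with virtually cyclic stabilizers.
\end{thmI}

No cocompactness or local finiteness is assumed here. Every finite subgroup of $\Out(F_k)$ is induced by an action on a graph \cite{Cu}. Theorem I shows that this realization theorem has no analogue in any higher dimension.

\begin{corI}[\ref{cor-realization}]
For every $n\geq 2$ there exist a torsion-free hyperbolic group $\Gamma$ with $\cd(\Gamma)=n$ and a finite subgroup of $\Out(\Gamma)$ that is not induced by an action on any $n$-dimensional $K(\Gamma,1)$.
\end{corI}

One might hope to repair Question A by adding a constant to the dimension, or by enlarging the family of stabilizers. Our second theorem rules out both.

\begin{thmII}[\ref{thm-gap}]
Let $n$ and $m$ be positive integers with $n\leq m\leq 3n/2$. There exists a CAT(0) group $G$, linear over $\BZ$, such that $\vcd(G)=n$ and
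\[
\dd_{\AM}(G)=\dd_{\VCYC}(G)=\dd_{\FIN}(G)=\gd_{\FIN}(G)=m .
\]
\end{thmII}

Thus the weak form of Brown's conjecture fails by the same factor $3/2$ that was known for the strong form.

Our groups are semidirect products $W_L\rtimes Q$, where $W_L$ is a graph product of cyclic groups of order $p$ over an $n$-dimensional flag complex $L$, and $Q$ is a finite group of symmetries of $L$. For $p=2$ this is the framework of Leary and Petrosyan \cite{LP}, and the mechanism by which $H^n(L;\BZ)=0$ lowers the virtual cohomological dimension is taken from \cite{LP,PP}. What is new is the choice of $L$ and the lower bound. We arrange that $G$ has an essential $n$-cycle built entirely from $p$-subgroups. Smith theory reproduces this cycle in the singular set of every finite-dimensional $\BF_p$-acyclic $G$-complex, and there it forces the dimension up. At the same time, relations between the norm elements of subgroups of $Q$, one of which has order prime to $p$, make $H^n(L;\BZ)$ vanish. Such norm relations are classical in number theory, see \cite{BFHP}. The use of Smith theory to carry a configuration of $p$-subgroups into an acyclic complex is familiar from the theory of Brown's $p$-subgroup complex \cite{Br82} and from the fixed point theorems of \cite{ABJLMS}.

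Section \ref{sec-obstruction} sets up the lower bound, Section \ref{sec-complex} constructs $L$, and Section \ref{sec-groups} introduces the groups. The theorems are proved in Section \ref{sec-proofs}.

\section{Smith Theory and Lower Bounds for the Dimension}\label{sec-obstruction}

In this section we describe a finite configuration of $p$-subgroups of a group $G$ that bounds the dimension of its actions from below. We then check that the bound is additive under direct products.

Throughout the section $p$ is a prime, and cellular chains and homology have coefficients in $\BF_p$. In a $G$-CW-complex the stabilizer $G_e$ of a cell $e$ fixes $e$ pointwise, so fixed point sets are subcomplexes. Acyclic complexes are nonempty.

\begin{defn}
For a group $H$, let $\Omega_p(H)$ be the subgroup generated by all elements whose order is a power of $p$. We call $H$ \emph{$p$-small} if $\Omega_p(H)$ is finite.
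\end{defn}

Finite groups are $p$-small for every $p$. For odd primes there are more examples.

\begin{lem}\label{lem-small}
Let $p$ be odd. Then virtually cyclic groups are $p$-small, and so are amenable subgroups of a finite direct product of hyperbolic groups.
\end{lem}
\begin{proof}
A virtually cyclic group has a finite normal subgroup with trivial, infinite cyclic or infinite dihedral quotient \cite[Proposition 4]{JL}. This normal subgroup contains all elements of odd order, which proves the first claim. If $H$ is an amenable subgroup of a finite product of hyperbolic groups, its projections $H_i$ to the factors are virtually cyclic. Hence $\Omega_p(H)\leq\prod_i\Omega_p(H_i)$ is finite.
\end{proof}

We need two classical facts.

\begin{thm}[Smith, see {\cite[VII.10.5]{Br82}}]\label{thm-smith}
Let $P$ be a finite $p$-group and let $X$ be a finite-dimensional $\BF_p$-acyclic $P$-CW-complex. Then $X^P$ is $\BF_p$-acyclic.
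\end{thm}

\begin{lem}[Acyclic carriers]\label{lem-carrier}
Let $K$ and $X$ be CW-complexes. Suppose that each cell $\sigma$ of $K$ is assigned an $\BF_p$-acyclic subcomplex $X_\sigma\subseteq X$, and that $X_\tau\subseteq X_\sigma$ whenever $\tau$ occurs in the cellular boundary $\partial\sigma$. Then there is an augmentation-preserving chain map $\varphi\colon C_*(K)\to C_*(X)$ with $\varphi(\sigma)\in C_*(X_\sigma)$ for all $\sigma$. Any two such maps differ by $\partial D+D\partial$, where $D(\sigma)\in C_*(X_\sigma)$ for all $\sigma$.
\end{lem}
\begin{proof}
Both $\varphi$ and $D$ are defined by induction on $\dim\sigma$. At each step one has to fill a reduced cycle of $X_\sigma$, which is possible by acyclicity.
\end{proof}

For a $G$-CW-complex $E$ we write $E^s$ for the subcomplex of points with nontrivial stabilizer.

\begin{defn}\label{def-obstruction}
Let $E$ be a model for $\uE G$ and let $m\geq1$. A \emph{$p$-obstruction of degree $m$} for $G$ consists of a finite regular CW-complex $K$, a finite $p$-subgroup $P_\sigma\leq G$ for each cell $\sigma$ of $K$, and a cellular map $\iota\colon K\to E$, subject to the following conditions.
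\begin{enumerate}
\item If $\tau$ is a face of $\sigma$, then $P_\sigma\leq P_\tau$.
\item For every cell $\sigma$ we have $\iota(\sigma)\subseteq E^{P_\sigma}$.
\item Let $K^s$ be the subcomplex formed by the cells with $P_\sigma\neq1$. Then the map $\iota_*\colon H_m(K,K^s)\to H_m(E,E^s)$ is nonzero.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop-obstruction}
Suppose that $G$ has a $p$-obstruction of degree $m$. Then every $\BF_p$-acyclic $G$-CW-complex with $p$-small stabilizers has dimension at least $m$.
\end{prop}
\begin{proof}
Let $X$ be such a complex and assume that $\dim X<m$. By Theorem \ref{thm-smith} each $X^{P_\sigma}$ is $\BF_p$-acyclic. By condition (1) and Lemma \ref{lem-carrier} there is an augmentation-preserving chain map
\[
\varphi\colon C_*(K)\to C_*(X)\qquad\text{with}\qquad \varphi(\sigma)\in C_*(X^{P_\sigma}).
\]
For a cell $e$ of $X$ the group $\Omega_e=\Omega_p(G_e)$ is finite, so $E^{\Omega_e}$ is contractible. If $e'$ occurs in $\partial e$, then $G_e\leq G_{e'}$ and therefore $E^{\Omega_{e'}}\subseteq E^{\Omega_e}$. A second application of Lemma \ref{lem-carrier} gives an augmentation-preserving chain map
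\[
\psi\colon C_*(X)\to C_*(E)\qquad\text{with}\qquad \psi(e)\in C_*(E^{\Omega_e}).
\]
If $e$ lies in $X^{P_\sigma}$, then $P_\sigma\leq\Omega_e$. Hence $\psi\varphi(\sigma)\in C_*(E^{P_\sigma})$. By condition (2), the chain map $\iota_\#$ induced by $\iota$ has the same property. Thus
\[
\iota_\#-\psi\varphi=\partial D+D\partial\qquad\text{with}\qquad D(\sigma)\in C_*(E^{P_\sigma}).
\]
In particular $D$ maps $C_*(K^s)$ into $C_*(E^s)$.

Now let $c\in C_m(K)$ satisfy $\partial c\in C_{m-1}(K^s)$. Since $X$ has no $m$-cells, $\varphi(c)=0$. Therefore $\iota_\#(c)=\partial Dc+D\partial c$ represents zero in $H_m(E,E^s)$. This contradicts condition (3).
\end{proof}

\begin{ex}\label{ex-tree}
Let $G=\BZ/p*\BZ/p$ and let $E$ be its Bass--Serre tree. Take for $K$ a closed edge of $E$, with each cell labelled by its stabilizer. The edge has trivial stabilizer and both of its endpoints lie in $E^s$. As $\dim E=1$, it represents a nonzero class in $H_1(E,E^s)$. So $G$ has a $p$-obstruction of degree $1$.
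\end{ex}

\begin{lem}\label{lem-product}
If $G_1$ and $G_2$ have $p$-obstructions of degrees $m_1$ and $m_2$, then $G_1\times G_2$ has a $p$-obstruction of degree $m_1+m_2$.
\end{lem}
\begin{proof}
The complex $E=E_1\times E_2$ is a model for $\uE(G_1\times G_2)$. Put $K=K_1\times K_2$ and $\iota=\iota_1\times\iota_2$, and label the cell $\sigma_1\times\sigma_2$ by $P_{\sigma_1}\times P_{\sigma_2}$. Conditions (1) and (2) are clear. Moreover
\[
K^s=(K_1^s\times K_2)\cup(K_1\times K_2^s),\qquad E^s=(E_1^s\times E_2)\cup(E_1\times E_2^s),
\]
so condition (3) follows from the K\"unneth formula over $\BF_p$.
\end{proof}

\section{Norm Relations and a Complex Without Top Cohomology}\label{sec-complex}

In this section we glue copies of a pseudomanifold with boundary according to the cosets of certain subgroups of a finite group $Q$. The result is a flag complex $L$ whose top cohomology vanishes.

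\subsection{The Finite Group}
Fix a prime $p$ and choose a prime $\ell\equiv1\pmod p$. Let $A=\BZ/\ell$, let $A\rtimes\BZ/p$ be a nonabelian semidirect product, and put
\[
Q=(A\rtimes\BZ/p)\times\BZ/p .
\]
Set $H_1=A$, and let $H_2,\dots,H_r$ be all the subgroups of $Q$ of order $p$. For $p=2$ we take $\ell=3$. Then $Q$ is dihedral of order $12$ and $r=8$.

\begin{lem}\label{lem-norm}
Let $\Lambda$ be an abelian group. Suppose that $f\colon Q\to\Lambda$ is a function with $\sum_{h\in H_j}f(qh)=0$ for all $q\in Q$ and all $1\leq j\leq r$. Then $f=0$.
\end{lem}
\begin{proof}
Let $U\leq Q$ be a subgroup which is the union of $t$ of the groups $H_j$, say $U_1,\dots,U_t$. These intersect pairwise trivially, so for every $q\in Q$
\[
0=\sum_{i=1}^t\sum_{h\in U_i}f(qh)=(t-1)f(q)+\sum_{u\in U}f(qu).
\]
The last sum vanishes, since $qU$ is a disjoint union of left cosets of $U_1$. Hence $(t-1)f=0$.

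The subgroup $A\rtimes\BZ/p$ is the union of $A$ and $\ell$ subgroups of order $p$, which gives $\ell f=0$. A Sylow $p$-subgroup $\BZ/p\times\BZ/p$ is the union of $p+1$ subgroups of order $p$, which gives $pf=0$. As $\ell$ and $p$ are coprime, $f=0$.
\end{proof}

\subsection{The Building Block}
A simplicial complex is \emph{flag} if any finite set of pairwise adjacent vertices spans a simplex. It is \emph{$k$-large} if it is flag and its $1$-skeleton has no induced cycle of length $j$ with $4\leq j<k$. In particular, $5$-large means flag with no induced square. Full subcomplexes inherit these properties. Distances between vertices are measured in the $1$-skeleton.

A \emph{gallery} is a sequence of $n$-simplices in which consecutive members share an $(n-1)$-face. By an \emph{$n$-pseudomanifold} we mean a finite simplicial complex $Y$ such that
\begin{itemize}
\item $Y$ is the union of its $n$-simplices, and any two of these are joined by a gallery;
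\item each $(n-1)$-simplex lies in exactly two $n$-simplices;
\item the link of each $(n-2)$-simplex is a single circle.
\end{itemize}

\begin{lem}\label{lem-Y}
For all $n\geq2$ and $r\geq1$ there is an oriented $5$-large $n$-pseudomanifold $Y$ with vertices $v_1,\dots,v_r$ at pairwise distance at least $5$.
\end{lem}
\begin{proof}
For $n=2$, take the quotient of the tiling of the plane by equilateral triangles by a sufficiently sparse lattice of translations.

For general $n$ we use a theorem of Januszkiewicz and \'Swi\k{a}tkowski \cite[Section 19]{JS}: for all $n$ and all $k\geq6$ there is a finite oriented $k$-large $n$-pseudomanifold $Y$. Their examples are developments of simplices of finite groups, in which the codimension one faces carry groups of order two and these generate all the other groups. So they satisfy the connectivity conditions in our definition.

In a $k$-large complex every edge loop of length less than $k$ is null-homotopic, as one sees by cutting it along diagonals. The group $\pi_1(Y)$ is generated by loops of length at most $2\operatorname{diam}(Y)+1$. A simply connected $6$-large complex is contractible \cite[Theorem 4.1]{JS}, whereas $H_n(Y;\BZ)\neq0$. Hence $2\operatorname{diam}(Y)+1\geq k$. For $k=10r$ we can therefore choose the $v_j$ along a geodesic.
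\end{proof}

Fix $n\geq2$, and take $Y$ and $v_1,\dots,v_r$ as in the lemma, with $r$ as in the previous subsection. Let $B$ be the full subcomplex of $Y$ spanned by all vertices other than $v_1,\dots,v_r$, and let $M_j$ be the link of $v_j$. Since $Y$ is flag, the $M_j$ are full subcomplexes of $B$. They have dimension $n-1$ and pairwise distance at least $3$.

Each $(n-1)$-simplex $\tau$ of $M_j$ lies in exactly one $n$-simplex $\tau^+$ of $B$. Every other $(n-1)$-simplex of $B$ lies in exactly two. So the sum $[B]$ of the oriented $n$-simplices of $B$ satisfies
\[
\partial[B]=[M_1]+\dots+[M_r],
\]
where $[M_j]$ is a cycle in which each $(n-1)$-simplex of $M_j$ has coefficient $\pm1$.

\begin{lem}\label{lem-gallery}
Let $z$ be an $n$-chain of $B$ with coefficients in an abelian group $\Lambda$, and suppose that $\partial z$ is supported on $M_1\cup\dots\cup M_r$. Then $z=\lambda[B]$ for some $\lambda\in\Lambda$.
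\end{lem}
\begin{proof}
The coefficients of $z$ agree on any two oriented $n$-simplices of $B$ that share an $(n-1)$-face. So it suffices to join any two $n$-simplices of $B$ by a gallery in $B$.

Start with a gallery in $Y$ without consecutive repetitions. Each passage through the star of some $v_j$ has the form
\[
\tau_0^+,\ v_j*\tau_0,\ \dots,\ v_j*\tau_t,\ \tau_t^+ ,
\]
where $\tau_i$ and $\tau_{i+1}$ are $(n-1)$-simplices of $M_j$ meeting in an $(n-2)$-simplex $\rho_i$. The link of $\rho_i$ is a circle through $v_j$. It contains none of the other removed vertices, since these are too far from $v_j$. Going around this circle in the direction that avoids $v_j$ joins $\tau_i^+$ to $\tau_{i+1}^+$ inside $B$. In this way every passage can be replaced by a gallery in $B$.
\end{proof}

\subsection{The Complex $L$}
We define
\[
L=(Q\times B)/\!\sim,\qquad\text{where }(q,x)\sim(qh,x)\text{ for }x\in M_j\text{ and }h\in H_j .
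\]
The group $Q$ acts on $L$ by left multiplication on the first coordinate. We write $qB$ for the image of $\{q\}\times B$ and identify $B$ with $1B$. The subcomplexes $qM_j$, indexed by $j$ and the coset $qH_j$, are pairwise disjoint, and $qH_jq^{-1}$ fixes $qM_j$ pointwise.

Call a vertex \emph{inner} if it lies in no $qM_j$. An inner vertex belongs to only one copy $qB$, and this copy contains every simplex through that vertex. A simplex without inner vertices lies in a single $qM_j$. It follows that $L$ is an $n$-dimensional simplicial complex, and that each $qB$ is a full subcomplex isomorphic to $B$. Every $n$-simplex has an inner vertex, so $Q$ permutes the $n$-simplices freely.

\begin{prop}\label{prop-L}
The complex $L$ is $5$-large, and $H^n(L;\Lambda)=0$ for every abelian group $\Lambda$.
\end{prop}
\begin{proof}
Let $U$ be a set of pairwise adjacent vertices of $L$, or the vertex set of an induced square. Since the copies $qB$ are full and $5$-large, the first claim follows once we show that $U$ lies in one of them.

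The image of $U$ under the projection $\pi\colon L\to B$ has diameter at most $2$, so it meets at most one $M_j$. If it meets none, then $U$ is a connected set of inner vertices and lies in one copy of $B$. Suppose that it meets $M_j$. As $U$ is connected, there is a $q\in Q$ such that $U$ lies in $\bigcup_{h\in H_j}qhB$ and all vertices of $U$ that are not inner lie in $qM_j$.

Assume that $U$ is not contained in a single copy. Then it contains inner vertices $z,z'$ from different copies. These are not adjacent, so $U$ is an induced square $z,x,z',y$. The common neighbours $x,y$ of $z$ and $z'$ cannot be inner, so they are non-adjacent vertices of $qM_j$. But then $v_j,\pi(x),\pi(z),\pi(y)$ is an induced square in $Y$, a contradiction.

For the second claim, let $z$ be an $n$-cycle of $L$ with coefficients in $\BQ/\BZ$. By Lemma \ref{lem-gallery}, $z=\sum_{q\in Q}f(q)\,q[B]$ for some function $f\colon Q\to\BQ/\BZ$. We have
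\[
0=\partial z=\sum_{j=1}^r\ \sum_{qH_j\in Q/H_j}\Big(\sum_{h\in H_j}f(qh)\Big)\,q[M_j],
\]
so $f=0$ by Lemma \ref{lem-norm}. Thus $\Hom(H^n(L;\BZ),\BQ/\BZ)=H_n(L;\BQ/\BZ)=0$, which gives $H^n(L;\BZ)=0$. Since $L$ is finite of dimension $n$, we get $H^n(L;\Lambda)=H^n(L;\BZ)\otimes\Lambda=0$.
\end{proof}

\section{Finite Extensions of Graph Products}\label{sec-groups}

In this section we attach a group to the $Q$-complex $L$. We show that its virtual cohomological dimension is $n$ and that it has a $p$-obstruction of degree $n+1$.

\subsection{The Group and Its Classifying Space}
For a finite flag complex $J$, let
\[
W_J=\langle\, s_v\ (v\text{ a vertex of }J)\mid s_v^p=1,\ [s_v,s_w]=1\text{ if $v$ and $w$ are adjacent}\,\rangle
\]
be the graph product of cyclic groups of order $p$. For $p=2$ this is a right-angled Coxeter group. If $J_0$ is a full subcomplex, then $W_{J_0}$ is a retract of $W_J$. In particular each simplex $\sigma$ gives a subgroup $W_\sigma\cong(\BZ/p)^{\dim\sigma+1}$, and we put $W_\emptyset=1$.

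Let $E_J$ be the order complex of the set of all cosets $wW_\sigma$, ordered by inclusion, where $w\in W_J$ and $\sigma$ is a simplex of $J$ or empty. It has dimension $\dim J+1$. We use the following known results.
\begin{itemize}
\item The complex $E_J$ is a subdivided CAT(0) cube complex, whose cubes are the intervals of the poset \cite{Da,Me}.
\item If $J$ is $5$-large, then $W_J$ is hyperbolic \cite{Me}.
\item The group $W_J$ is linear over $\BZ$. Indeed, as in \cite{HW}, it embeds in the graph product of symmetric groups of degree $p$. The latter is a Coxeter group with labels $2$, $3$ and $\infty$, so its Tits representation is integral.
\end{itemize}

The group $Q$ acts on $W_L$ by permuting the generators. We set
\[
G_{n,p}=W_L\rtimes Q .
\]
This group is hyperbolic by Proposition \ref{prop-L}. It is linear over $\BZ$, as one sees by inducing a faithful integral representation from $W_L$. The action of $W_L$ on $E=E_L$ extends to $G_{n,p}$ by $q\cdot wW_\sigma=(qwq^{-1})W_{q\sigma}$. The extended action is proper, cocompact and isometric, and it preserves the order. Finite subgroups have nonempty convex fixed point sets \cite[II.2.8]{BH}. Hence $E$ is a model for $\uE G_{n,p}$ of dimension $n+1$.

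We identify the barycentric subdivision $L'$ with the link of the vertex $W_\emptyset$ in $E$, by sending a simplex $\sigma$ of $L$ to the vertex $W_\sigma$. A prime denotes barycentric subdivision, also for chains.

\subsection{The Virtual Cohomological Dimension}
Let $\Gamma_J$ be the commutator subgroup of $W_J$. It has finite index. Each $W_\sigma$ injects into the abelianization of $W_J$, so $\Gamma_J$ acts freely on $E_J$. In particular $\Gamma_J$ is torsion-free and $E_J/\Gamma_J$ is a $K(\Gamma_J,1)$.

\begin{prop}\label{prop-vcd}
We have $\cd(\Gamma_L)\leq n$, and the subgroup $\Gamma_{M_1}\leq\Gamma_L$ satisfies $H_n(\Gamma_{M_1};\BQ)\neq0$. Consequently $\vcd(G_{n,p})=n$.
\end{prop}
\begin{proof}
Write $\Gamma=\Gamma_L$. Let $E_0\subseteq E$ be the subcomplex spanned by the cosets $wW_\sigma$ with $\sigma\neq\emptyset$. It has dimension $n$. The complex $E$ is obtained from $E_0$ by attaching a cone on $wL'$, with apex $wW_\emptyset$, for each $w\in W_L$. The group $\Gamma$ permutes these cones freely. Hence for every $\BZ\Gamma$-module $\Lambda$,
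\[
H^{n+1}(E/\Gamma,E_0/\Gamma;\Lambda)\cong\prod_{\Gamma\backslash W_L}H^n(L;\Lambda),
\]
where on the right $\Lambda$ is regarded as an abelian group. This vanishes by Proposition \ref{prop-L}. Since also $H^{n+1}(E_0/\Gamma;\Lambda)=0$, we obtain $H^{n+1}(\Gamma;\Lambda)=0$. Thus $\cd(\Gamma)\leq n$.

Now write $M=M_1$, a full subcomplex of $L$. The finite abelian group $W_M/\Gamma_M$ acts on the $n$-dimensional complex $E_M/\Gamma_M$. In this complex consider the $n$-chain
\[
z=\prod_{v}(1-s_v)\cdot\big(W_\emptyset*[M]'\big),
\]
where $v$ runs over the vertices of $M$. It is nonzero, because $W_M/\Gamma_M$ acts freely on the orbit of the apex $W_\emptyset$. Its boundary is $\prod_v(1-s_v)\cdot[M]'$. Each simplex $W_{\sigma_0}<\dots<W_{\sigma_{n-1}}$ of $M'$ is fixed by $s_v$ for $v\in\sigma_0$, so this boundary is zero. Thus $z$ is a nonzero cycle in the top dimension, and $H_n(\Gamma_M;\BQ)\neq0$.
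\end{proof}

\subsection{The Obstruction}
The next proposition is the heart of the argument. The only subgroup on our list that is not a $p$-group is $H_1=A$. We avoid it by using two copies of $B$ whose boundaries cancel along $M_1$.

\begin{prop}\label{prop-main}
The group $G_{n,p}$ has a $p$-obstruction of degree $n+1$.
\end{prop}
\begin{proof}
For each $j\geq2$ and each coset $qH_j$, attach to $L'$ a cone on the subcomplex $qM_j'$ with a new apex $u(j,qH_j)$. Call the resulting simplicial complex $\widehat L$. Let $K$ be the cone on $\widehat L$ with apex $u$. We label the simplices of $K$ as follows.
\begin{itemize}
\item A simplex containing $u$ gets the trivial group.
\item A simplex of $\widehat L$ containing $u(j,qH_j)$ gets $qH_jq^{-1}$.
\item A simplex $\sigma_0<\dots<\sigma_k$ of $L'$ gets $W_{\sigma_0}\times qH_jq^{-1}$ if it lies in some $qM_j'$ with $j\geq2$. Otherwise it gets $W_{\sigma_0}$.
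\end{itemize}
In the last item, $qH_jq^{-1}$ fixes $\sigma_0$ pointwise and therefore commutes with $W_{\sigma_0}$. So all labels are finite $p$-subgroups of $G_{n,p}$. Passing to a face can only enlarge the label, which is condition (1) of Definition \ref{def-obstruction}. Moreover $K^s=\widehat L$.

Let $\iota\colon K\to E$ be the simplicial map which is the inclusion on $L'$ and sends $u$ and all the $u(j,qH_j)$ to $W_\emptyset$. The group $W_{\sigma_0}$ fixes the vertex $W_\sigma$ whenever $\sigma_0\subseteq\sigma$. The group $qH_jq^{-1}$ fixes $W_\emptyset$ and all of $qM_j'$. Hence condition (2) holds.

To check condition (3), we use coefficients in $\BF_p$. Choose $a\in A$ with $a\neq1$ and put
\[
b=[B]'-a[B]'\in C_n(L').
\]
This chain is nonzero, since $B$ and $aB$ have no $n$-simplex in common. As $a\in H_1$, we have $a[M_1]=[M_1]$. Therefore
\[
\partial b=\sum_{j=2}^r\big([M_j]'-a[M_j]'\big).
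\]
Each term on the right is filled by one of the attached cones, so
\[
\zeta=b-\sum_{j=2}^r\big(u(j,H_j)*[M_j]'-u(j,aH_j)*a[M_j]'\big)
\]
is an $n$-cycle of $\widehat L$. Hence $c=u*\zeta$ is a relative $(n+1)$-cycle of $(K,K^s)$. A simplex containing both $u$ and some $u(j,qH_j)$ is collapsed by $\iota$, and so
\[
\iota_\#(c)=W_\emptyset*b .
\]
This is a nonzero combination of simplices $W_\emptyset<W_{\sigma_0}<\dots<W_{\sigma_n}$, in which $\sigma_n$ is an $n$-simplex of $L$. The stabilizer of the vertex $W_\emptyset$ in $G_{n,p}$ is $Q$, and $Q$ permutes the $n$-simplices of $L$ freely. So none of these simplices lies in $E^s$. Since $E$ has no cells of dimension $n+2$, the class of $\iota_\#(c)$ in $H_{n+1}(E,E^s;\BF_p)$ is nonzero.
\end{proof}

\begin{rem}
The subgroup $A$ plays no role in the labels, but it cannot be omitted from the construction. If we glued only along $M_2,\dots,M_r$ and capped off the copies of $M_1$ separately, then the sum of all capped copies of $B$ would be an $n$-cycle modulo $p$, and the virtual cohomological dimension would be $n+1$. Gluing along $M_1$ destroys this cycle because $|A|$ is prime to $p$, while the chain $[B]-a[B]$ survives as a relative cycle.
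\end{rem}

\section{Groups That Answer Brown's Question}\label{sec-proofs}

We can now assemble the results stated in the introduction.

\begin{thm}\label{thm-hyperbolic}
Let $n\geq2$ and let $p$ be a prime. The group $G=G_{n,p}$ is hyperbolic and linear over $\BZ$, and
\[
\vcd(G)=n,\qquad \dd_{\FIN}(G)=\gd_{\FIN}(G)=n+1 .
\]
Every $\BF_p$-acyclic $G$-CW-complex with finite stabilizers has dimension at least $n+1$. If $p$ is odd, the same is true for virtually cyclic stabilizers. If $p=2$, then $G$ contains a right-angled Coxeter group as a subgroup of index $12$.
\end{thm}
\begin{proof}
Hyperbolicity and linearity were noted in Section \ref{sec-groups}, and $\vcd(G)=n$ is Proposition \ref{prop-vcd}. The lower bounds follow from Propositions \ref{prop-main} and \ref{prop-obstruction} together with Lemma \ref{lem-small}. They are attained by $E$. For $p=2$, the subgroup $W_L$ is a right-angled Coxeter group of index $|Q|=12$.
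\end{proof}

\begin{cor}\label{cor-realization}
For every $n\geq2$ there exist a torsion-free hyperbolic group $\Gamma$ with $\cd(\Gamma)=n$ and a finite subgroup $F\leq\Out(\Gamma)$ with the following property. No $F$-CW-complex of dimension at most $n$ is a $K(\Gamma,1)$ on which $F$ induces the given outer automorphisms.
\end{cor}
\begin{proof}
Let $G=G_{n,2}$, let $\Gamma=\Gamma_L$, which is normal in $G$, and let $F$ be the image of $G$ in $\Out(\Gamma)$. The group $\Gamma$ is torsion-free, hyperbolic and not cyclic, so its centre is trivial. Hence the conjugation map from $G$ to the preimage $\widetilde F\leq\Aut(\Gamma)$ of $F$ is injective on $\Gamma$. In particular it has finite kernel.

Suppose that $Z$ is an $F$-CW-complex as in the statement. The lifts of the elements of $F$ to the universal cover $\widetilde Z$ form an extension of $\Gamma$ by $F$ that acts properly on $\widetilde Z$. Since $\Gamma$ has trivial centre, conjugation identifies this extension with $\widetilde F$. So $G$ acts properly on the contractible complex $\widetilde Z$, contrary to Theorem \ref{thm-hyperbolic}.
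\end{proof}

\begin{thm}\label{thm-gap}
Let $n$ and $m$ be positive integers with $n\leq m\leq3n/2$. Put $k=m-n$ and $j=3n-2m$. Then
\[
G=(G_{2,3})^k\times(\BZ/3*\BZ/3)^j
\]
is a CAT(0) group that is linear over $\BZ$. It satisfies $\vcd(G)=n$ and
\[
\dd_{\AM}(G)=\dd_{\VCYC}(G)=\dd_{\FIN}(G)=\gd_{\FIN}(G)=m .
\]
\end{thm}
\begin{proof}
Note that $2k+j=n$ and $3k+j=m$. All factors are linear over $\BZ$, hence so is $G$. The group $G$ acts properly and cocompactly on the product of $k$ copies of the $3$-dimensional CAT(0) complex $E$ and $j$ trees. This product is a model for $\uE G$, so $\gd_{\FIN}(G)\leq m$.

By Proposition \ref{prop-main}, Example \ref{ex-tree} and Lemma \ref{lem-product}, $G$ has a $3$-obstruction of degree $m$. Its amenable subgroups are $3$-small by Lemma \ref{lem-small}. So Proposition \ref{prop-obstruction} gives
\[
m\leq\dd_{\AM}(G)\leq\dd_{\VCYC}(G)\leq\dd_{\FIN}(G)\leq\gd_{\FIN}(G)\leq m .
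\]

Finally, the product of $(\Gamma_L)^k$ with $j$ free groups has finite index in $G$. By Proposition \ref{prop-vcd} its cohomological dimension is at most $2k+j=n$. It contains $(\Gamma_{M_1})^k\times\BZ^j$, which has nonzero rational homology in degree $n$ by the same proposition and the K\"unneth formula. Hence $\vcd(G)=n$.
\end{proof}

\begin{ex}
The simplest counterexamples come from $n=p=2$. Here $B$ is a torus with eight holes, and $L$ consists of twelve copies of $B$ glued along their boundary circles. Let $D_\infty=\BZ/2*\BZ/2$. The argument above, with $p=2$ and finite stabilizers, shows that $G_{2,2}\times(D_\infty)^j$ has virtual cohomological dimension $j+2$ and does not act properly on a contractible complex of that dimension. Neither this example nor Theorem \ref{thm-gap} depends on \cite{JS}, which is needed only to obtain hyperbolic groups for $n\geq3$.
\end{ex}

\begin{rem}
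Nucinkis introduced a relative cohomological dimension as an algebraic counterpart of $\dd_{\FIN}$ for arbitrary groups \cite{Nu}. For virtually torsion-free groups it agrees with the virtual cohomological dimension \cite{MPN}. So Theorem \ref{thm-gap} shows that these algebraic and geometric dimensions can differ by an arbitrarily large amount.
\end{rem}

\begin{rem}
We do not know whether the factor $3/2$ can be improved, or whether $\dd_{\FIN}(G)-\vcd(G)$ is unbounded among hyperbolic groups. All our groups have a cocompact model for $\uE G$. They therefore say nothing about the problem, arising from \cite{KM}, of whether $\dd_{\FIN}(G)<\infty$ implies $\gd_{\FIN}(G)<\infty$. Our results concern dimension only, and do not address the questions about finite type treated in \cite{vPW}.
\end{rem}

\end{document}
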